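\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmM}{Main Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\si}{\sigma}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title[Unicritical polynomials need not be rigid]{Unicritical polynomials need not be combinatorially rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every degree $d\ge 3$, we find unicritical polynomials with only repelling cycles that share their rational lamination with a continuum of polynomials of degree $d$. These continua are impressions of critical portraits with aperiodic kneading, which confirms a conjecture of Kiwi.
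\end{abstract}

\maketitle

\section{Introduction}

The \emph{rational lamination} of a polynomial with connected Julia set records which external rays of rational arguments land together. In degree two, this record underlies the pinched disk model of the Mandelbrot set. Local connectivity of the Mandelbrot set amounts to the claim that the record suffices to tell apart any two polynomials $z^2+c$ all of whose cycles are repelling.

Blokh, Oversteegen and Timorin \cite{bot} use the same record to model the cubic connectedness locus. Their model ignores what happens inside renormalization loci, and one may try to refine it by repeating the construction in each of them. By \cite{hen}, such a process cannot separate all polynomials with only repelling cycles. One could still hope that it isolates those whose combinatorics is that of a single critical point, and thus recovers at least the family $z^3+c$.

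We show that this hope is unfounded, in every degree $d\ge 3$. We construct a polynomial $z^d+c$ with only repelling cycles that has the same rational lamination as a polynomial with two distinct critical values. The two are joined by a continuum on which the lamination is constant and all cycles are repelling. Thus, even in the absence of non-repelling cycles, the lamination does not determine the number of critical points.

To our knowledge, earlier examples of non-rigidity among polynomials with only repelling cycles do not involve unicritical laminations.

\section{Statement of the main results}\label{s:main}

Let $\Pc_d$ be the space of monic centered polynomials of degree $d\ge 3$. It contains the \emph{connectedness locus} $\M_d$, where all critical orbits are bounded, and the \emph{shift locus} $\Sc_d$, where all of them escape. Call $f\in\M_d$ \emph{repelling} if all its cycles are repelling. Set $\si(\theta)=d\theta$ for $\theta\in\R/\Z$.

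A \emph{critical portrait} is a collection $\K$ of pairwise unlinked subsets $\Theta\subset\R/\Z$ such that $|\Theta|\ge 2$, $|\si(\Theta)|=1$ and $\sum(|\Theta|-1)=d-1$. It has \emph{aperiodic kneading} if none of its angles has a periodic one-sided itinerary with respect to the partition of the circle defined by $\K$. Every angle $\theta$ defines the \emph{unicritical portrait} $\K_\theta=\{\si^{-1}(\theta)\}$.

Kiwi \cite{kiw97,kiw05} assigns a portrait $\K(g)$ to every $g$ in a dense subset of $\Sc_d$; the details are recalled in Section \ref{s:rays}. The \emph{impression} $I(\K)$ is the set of all $f\in\M_d$ that are limits of such polynomials $g_k$ with $\K(g_k)\to\K$. Impressions are continua, and they cover $\ol{\Sc_d}\cap\M_d$.

The \emph{Multibrot set} is $\M_d^u=\{c\in\C\mid u_c\in\M_d\}$, where $u_c(z)=z^d+c$. Its complement is uniformized by the B\"ottcher coordinate of the critical value of $u_c$. Let $I^u(\theta)\subset\M^u_d$ be the prime end impression of the parameter ray of argument $\theta$.

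\begin{thmM}
Let $d\ge 3$, and let $a$, $b$ be positive integers with $a+b=d-1$. Every open arc of $\R/\Z$ contains uncountably many angles $\theta$ with the following properties.
\begin{enumerate}
\item The portrait $\K_\theta$ has aperiodic kneading. All polynomials in the continuum $I(\K_\theta)$ are repelling and have the same rational lamination.
\item The set $I^u(\theta)$ is a single point $c$, and $u_c\in I(\K_\theta)$.
\item The continuum $I(\K_\theta)$ also contains a polynomial with exactly two critical points, of multiplicities $a$ and $b$, and with two distinct critical values.
\end{enumerate}
\end{thmM}

By (2), the impression of $\theta$ is trivial within the unicritical family. By (3), it is nontrivial in the full parameter space. For $d=3$, it follows that the model of \cite{bot}, and any refinement of it defined in terms of rational laminations, collapses a continuum that joins a polynomial $z^3+c$ to a polynomial with two simple critical points.

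A repelling polynomial is \emph{combinatorially rigid} if no other repelling polynomial in $\M_d$ has the same rational lamination. Rigidity is known for polynomials that are at most finitely renormalizable; see \cite{akls} for the unicritical family and \cite{kvs} for the general case. Kiwi conjectured in the introduction to \cite{kiw97} that, for $d\ge 3$, some portraits with aperiodic kneading have nontrivial impressions. The Main Theorem confirms this, with portraits of the simplest possible kind. The closest earlier result is due to Henriksen \cite{hen}, who built two combinatorially equivalent, non-conjugate cubic polynomials out of a quadratic Julia set that is not locally connected. Non-rigidity in the presence of attracting cycles is studied in \cite{wan}.

Our construction is modeled on the towers of satellite bifurcations used by Douady and S{\o}rensen to obtain Julia sets that are not locally connected \cite{mil00,sor}. The new ingredient is to place one critical value \emph{on} the bifurcating cycle, and to transfer it to the newborn cycle at every step. The transfers can be made arbitrarily small, so the two critical values never approach each other. At the same time, they are confined to ever narrower sectors between external rays. We do not determine the topological type of $I(\K_\theta)$, and our results do not decide Milnor's question \cite{mil92} of whether $\M_3$ is path connected.

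\section{Rays, portraits and impressions}\label{s:rays}

Our reference for Julia sets, external rays and parabolic points is \cite{mil06}. Write $R_f(\theta)$ for the external ray of $f$ of argument $\theta$. The following facts hold for $f\in\M_d$. Every rational ray lands at a point that eventually maps to a repelling or parabolic cycle. If a ray of period $k$ lands at a parabolic point $z$, then $(f^k)'(z)=1$. A repelling periodic point is the landing point of a nonempty finite set of rays, all of them periodic. Recall also that $\M_d$ is compact \cite{bh}.

As in \cite{bot}, call a point \emph{stable} if its orbit ends in a repelling cycle and contains no critical points. For a finite set $A$ of rational angles, let $G_f(A)$ be the union of the rays $R_f(\theta)$, $\theta\in A$, and their landing points.

\begin{lem}[\cite{dh}, {\cite[Lemma B.1]{gm}}]\label{l:stable}
Let $f\in\M_d$, and suppose that all rays $R_f(\theta)$, $\theta\in A$, land at stable points. If $g\in\Pc_d$ is close enough to $f$, then the rays $R_g(\theta)$, $\theta\in A$, avoid the precritical points of $g$ and land at the holomorphic continuations of these stable points. The closed rays depend continuously on $g$.
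\end{lem}

In particular, the same rays of $G_g(A)$ land together for all $g$ near $f$. A point that depends continuously on $g$ and is off $G_f(A)$ for $g=f$ stays in the corresponding component of $\C\sm G_g(A)$.

\begin{dfn}[Sectors and traps]
Two rays with a common landing point cut the plane into two open \emph{sectors}, with this point as their \emph{vertex}. The \emph{arc} of a sector is the open arc of $\R/\Z$ on which it abuts at infinity, and its \emph{width} is the length of this arc. If at least two rays land at $x$, the \emph{sectors at $x$} are the components of the complement of $x$ and all these rays. A \emph{trap} of $f$ is a sector that is bounded by rational rays, has a stable vertex, and contains all critical values of $f$.
\end{dfn}

By Lemma \ref{l:stable}, a trap of $f\in\M_d$ persists, with the same arc, in a neighborhood of $f$ in $\Pc_d$. We need three more known results.

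\begin{thm}[{\cite[Theorem 3.3]{gm}}]\label{t:gm}
Let $f\in\M_d$, and let $A$ be the set of all angles fixed by $\si^p$. Then distinct attracting fixed points of $f^p$ lie in distinct components of $\C\sm G_f(A)$.
\end{thm}

\begin{thm}[Pommerenke--Levin--Yoccoz inequality \cite{hub}]\label{t:ply}
Let $f\in\M_d$, and let $x$ be a repelling fixed point of $f^p$ with multiplier $\rho$. Suppose that exactly $k$ rays land at $x$, and that $f^p$ permutes them with rotation number $r$. Then
$$|\log\rho-2\pi i r|\le \frac{2p\log d}{k}$$
for some value of the logarithm.
\end{thm}

For $g\in\Sc_d$, an \emph{external radius} is a gradient line of the Green function that descends from infinity, up to the first precritical point it meets, if any. Say that $g$ is \emph{visible} if every critical value lies on an external radius, and every critical point of local degree $k$ is the endpoint of $k$ external radii. The arguments of the radii ending at the critical points form the portrait $\K(g)$. The angles $\si(\Theta)$, $\Theta\in\K(g)$, are the arguments of the radii through the critical values; call them the \emph{value angles} of $g$. The topology on portraits is generated by the sets $\{\K\mid X \text{ is unlinked with every }\Theta\in\K\}$, where $X\subset\R/\Z$ is closed.

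\begin{thm}[\cite{kiw97,kiw05}]\label{t:kiwi}
Visible polynomials are dense in $\Sc_d$, and every impression $I(\K)$ is compact and connected. If $\K$ has aperiodic kneading, then all polynomials in $I(\K)$ are repelling and have the same rational lamination. Otherwise, every polynomial in $I(\K)$ has a non-repelling cycle.
\end{thm}

\begin{lem}\label{l:conv}
Suppose that visible polynomials $g_k$ converge to $f\in\M_d$, and that all their value angles converge to $\theta$. Then $f\in I(\K_\theta)$. In particular, $u_c\in I(\K_\theta)$ for all $c\in I^u(\theta)$.
\end{lem}

\begin{proof}
A closed set $X$ unlinked with $\si^{-1}(\theta)$ lies in a closed arc disjoint from $\si^{-1}(\theta)$. For large $k$, this arc avoids all angles of $\K(g_k)$. Hence $\K(g_k)\to\K_\theta$. For the last claim, note that if $c\notin\M_d^u$, then $u_c$ is visible, and its value angle is the argument of the parameter ray through $c$.
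\end{proof}

The next lemma is a standard property of orbit portraits, cf.\ \cite{gm}.

\begin{lem}\label{l:narrow}
Let $O$ be a repelling cycle of $f\in\M_d$ containing no critical values, with at least two rays landing at each of its points. Among the sectors at the points of $O$, any one of minimal width contains a critical value.
\end{lem}

\begin{proof}
Let $S$ be a sector of minimal width at $f(x)$, where $x\in O$. If $S$ contains no critical values, then the local inverse of $f$ sending $f(x)$ to $x$ extends to $S$. It maps $S$ onto a sector at $x$ that is $d$ times narrower, a contradiction.
\end{proof}

\begin{lem}\label{l:center}
For every open arc $J\subset\R/\Z$, some $u_c$ with a periodic critical point has a trap whose arc has its closure in $J$.
\end{lem}

\begin{proof}
Choose $\theta_*\in J\sm\{0\}$ and a minimal $k$ with $\si^k(\theta_*)=0$. The parameter ray of argument $\theta_*$ lands at a point $c_*\in\partial\M^u_d$ such that $u=u_{c_*}$ is repelling and $R_u(\theta_*)$ lands at the critical value $c_*$, see \cite{dh,ems}. The map $u$ has $d$ distinct fixed points and only $d-1$ fixed rays. Hence it has a fixed point $x$ at which no fixed ray lands. At least two rays land at $x$, and the critical orbit avoids $x$.

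By Lemma \ref{l:narrow}, a narrowest sector $S$ at $x$ contains $c_*$. The set $u^{-1}(S)$ is connected and lies in one sector $S_0$ at $x$. The arc of $S_0$ then contains $d$ equally spaced angles, so $S_0$ has width greater than $1-1/d$. In particular, $S_0\ne S$ and $c_*\notin S_0$. Any other sector at $x$ has width less than $1/d$, so $\si$ maps its arc homeomorphically onto the arc of a different sector at $x$. Such an arc cannot contain $0$. Thus the arc of $S_0$ has the form $(\theta^-,\theta^+)$ with $\theta^-<0<\theta^+$, and it does not contain $\theta_*$.

Pulling $S_0$ back along $R_u(0)$, we obtain sectors $S_j$ with arcs $(\theta^-/d^j,\theta^+/d^j)$. All these pullbacks are univalent since the arcs do not contain $\theta_*$. For large $j$, the arc of $S_j$ contains none of the angles $\si^i(\theta_*)$, $0\le i<k$, so $S_j$ contains no critical values of $u^k$. Pull $S_j$ back by the branch of $u^{-k}$ that takes $R_u(0)$ to $R_u(\theta_*)$. The result is a sector containing $c_*$ whose vertex is an iterated preimage of $x$, that is, a trap. Its arc shrinks to $\theta_*$ as $j\to\infty$. It remains to recall that traps persist, and that parameters with a periodic critical point accumulate at every point of $\partial\M_d^u$.
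\end{proof}

\section{Tied polynomials and nodes}\label{s:nodes}

Fix $a$, $b$ as in the Main Theorem. Let $\Ec\cong\C^2$ be the family of polynomials $f\in\Pc_d$ given by
$$f'(z)=d\,(z-bs)^a(z+as)^b,\qquad f(0)=t,\qquad (s,t)\in\C^2.$$
Write $c_1=bs$, $c_2=-as$ for the critical points and $v_i=f(c_i)$ for the critical values. The line $s=0$ is the unicritical family. The coefficient of $z^{d-2}$ in $f$ is a nonzero multiple of $s^2$. Hence the polynomials with connected Julia sets form a compact subset of $\Ec$. Set
$$X_p=\{f\in\Ec\mid f^p(v_2)=v_2\},\qquad \rho_p(f)=(f^p)'(v_2).$$
Since $v_2$ escapes for some $f\in\Ec$, the set $X_p$ is an affine algebraic curve. Near any of its points, it is a finite union of holomorphically parameterized disks, called \emph{branches}.

\begin{lem}\label{l:basic}
Let $\rho$ be a root of unity or a number with $0<|\rho|<1$, and let $f\in X_p$ satisfy $\rho_p(f)=\rho$. Then $c_1$ has an infinite orbit and lies in the immediate basin of the cycle of $v_2$. All other cycles of $f$ are repelling, and in the parabolic case there is only one cycle of attracting petals. There are only finitely many such $f$ for given $p$ and $\rho$.
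\end{lem}

\begin{proof}
The immediate basin of an attracting cycle with nonzero multiplier contains a critical point with an infinite orbit, and so does every cycle of parabolic basins. The orbit of $c_2$ is finite. Thus $c_1$ serves the cycle of $v_2$, and there are no other cycles of attracting or parabolic basins. The closure of the postcritical set meets the Julia set at most in the cycle of $v_2$. Since it contains all Cremer points and boundaries of Siegel disks, there are none of those either. Finally, the maps $f$ in question form an affine algebraic set. This set is bounded because their Julia sets are connected, hence it is finite.
\end{proof}

It follows that $\rho_p$ is nonconstant on every branch through a map as in Lemma \ref{l:basic}. Observe also that the minimal period of $v_2$ is locally constant on the part of $X_p$ where $\rho_p\ne 1$, since there $v_2$ is a simple fixed point of $f^p$.

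\begin{dfn}[Tied polynomials, nodes]
A polynomial $f\in X_p$ is \emph{$p$-tied} if $v_2$ has minimal period $p$, $0<|\rho_p(f)|<1$, and $f^{pj}(v_1)\to v_2$ as $j\to\infty$. For $q\ge 2$, a \emph{$(p,q)$-node} is a limit $e$ of $p$-tied polynomials such that $\rho_p(e)=\exp(2\pi i/q)$.
\end{dfn}

By Lemma \ref{l:basic}, a $p$-tied polynomial is hyperbolic, and its critical values lie in the same Fatou component.

\begin{lem}\label{l:spread}
Let $Y\subset X_p$ be a connected set on which $0<|\rho_p|<1$. If one polynomial in $Y$ is $p$-tied, then all of them are.
\end{lem}

\begin{proof}
The minimal period of $v_2$ is constant on $Y$. By Lemma \ref{l:basic}, for $f\in Y$ the sequence $f^{pj}(v_1)$ converges to $f^i(v_2)$ for a unique $i\in\Z/p\Z$. Since the cycle is attracting, $i$ is locally constant.
\end{proof}

Nodes inherit the essential properties of tied polynomials.

\begin{lem}\label{l:node}
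Let $e$ be a $(p,q)$-node.
\begin{enumerate}
\item The point $v_2$ has minimal period $p$. A rational ray whose eventual period is not divisible by $pq$ lands at a stable point.
\item If all rays of $G_e(A)$ land at stable points, then $v_1$ and $v_2$ lie in the same component of $\C\sm G_e(A)$.
\item We have $e^{pqj}(v_1)\to v_2$ as $j\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The first claim holds since $\rho_p(e)\ne 1$. A periodic ray landing on the cycle of $v_2$ has period divisible by $pq$, and all other cycles are repelling. An iterated preimage of a repelling cycle is not critical, because $c_1$ is in the Fatou set and $c_2$ maps to the parabolic cycle.

(2) Neither $v_1$ nor $v_2$ is stable, so both are off $G_e(A)$. If $G_e(A)$ separated them, then, by Lemma \ref{l:stable}, the graph $G_g(A)$ would separate the critical values of a nearby $p$-tied polynomial $g$. However, they lie in one Fatou component of $g$.

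(3) Let $A$ be the set of angles fixed by $\si^p$. By (1), these rays land at stable points. Apply Theorem \ref{t:gm} to a nearby $p$-tied polynomial and use Lemma \ref{l:stable}. We see that the $p$ points of the parabolic cycle of $e$ lie in distinct components of $\C\sm G_e(A)$. By Lemma \ref{l:basic}, the sequence $e^{pqj}(v_1)$ converges to a point $x$ of this cycle, and $x$ is on the boundary of the Fatou component of $v_1$. Thus $x$ and $v_1$ lie in the same component of $\C\sm G_e(A)$. By (2), we have $x=v_2$.
\end{proof}

\begin{lem}\label{l:shift}
Every node belongs to $\ol{\Sc_d}$.
\end{lem}

\begin{proof}
Let $e$ be a $(p,q)$-node, and let $D$ be an arbitrarily small branch of $X_p$ at $e$ containing $p$-tied polynomials. By Lemma \ref{l:spread}, they form an open subset of $D$. Suppose that the orbit of $v_1$ is bounded for all $f\in D$. By Vitali's theorem, $f^{pj}(v_1)\to v_2$ for all $f\in D$. On the nonempty open subset of $D$ where $|\rho_p|>1$, this forces $f^{pj}(v_1)=v_2$ for some $j$ depending on $f$. None of these equations holds at $e$, so together they have only countably many solutions in $D$, a contradiction.

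Thus $v_1$ escapes for some $g\in D$. Moving $g$ slightly within $D$, we may assume that $|\rho_p(g)|\ne 0,1$. Then $|\rho_p(g)|>1$ by Lemma \ref{l:basic}. Suppose that the orbit of $v_2$ is bounded for all $f$ in a neighborhood of $g$ in $\Ec$. Then the functions $f\mapsto f^{pj}(v_2)$ are equicontinuous at $g$. Hence, for $f$ near $g$, the whole $f^p$-orbit of $v_2$ stays close to a repelling fixed point of $f^p$, and so $v_2$ is this fixed point. This is impossible, as $X_p$ has empty interior. Therefore both critical values escape for some polynomials arbitrarily close to $g$.
\end{proof}

The next lemma provides the starting point of the construction.

\begin{lem}\label{l:start}
For every open arc $J\subset\R/\Z$, some node has a trap whose arc has its closure in $J$.
\end{lem}

\begin{proof}
Let $u\in\Ec$ be the unicritical polynomial from Lemma \ref{l:center}, let $p$ be the period of its critical point $0$, and let $J_0$ be the arc of its trap. For $f\in\Ec$ near $u$, let $x(f)$ be the continuation of the periodic point $0$. The polynomial
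$$\kappa\mapsto\int_{-a}^{\kappa}(w-b)^a(w+a)^b\,dw$$
has degree $d$ and vanishes at $-a$ to order $b+1<d$. Let $\kappa\ne -a$ be another root. Then $\kappa\neq b$, since the integrand has constant sign on $(-a,b)$. By homogeneity, $f(\kappa s)=f(c_2)=v_2$ for all $f\in\Ec$.

The analytic set $\{x(f)=\kappa s\}$ contains $u$, has positive dimension, and meets the line $s=0$ in a finite set. Hence it contains polynomials $g$ with $s\ne 0$ arbitrarily close to $u$. For such $g$, the point $v_2=g(x(g))$ lies on an attracting cycle of period $p$. This cycle contains no critical points, because $\kappa\ne -a,b$. Since $v_1$ is close to $v_2$, the polynomial $g$ is $p$-tied. It also has a trap with arc $J_0$.

Let $Y$ be the component of $\{f\in X_p\mid 0<|\rho_p(f)|<1\}$ containing $g$. By Lemma \ref{l:spread}, it consists of $p$-tied polynomials; in particular, it is bounded. The set $\rho_p(Y)$ is open, and it is closed in the punctured unit disk. Hence it is the whole punctured disk, and $\ol Y$ contains a $(p,q)$-node $e$ for every $q\ge 2$. Take $q$ greater than the eventual period of the endpoints of $J_0$. By Lemma \ref{l:node} and the hyperbolicity of tied polynomials, the two corresponding rays land at stable points for all maps in the connected set $Y\cup\{e\}$. No critical value of these maps is stable. By Lemma \ref{l:stable}, having a trap with arc $J_0$ is a locally constant property on $Y\cup\{e\}$. Thus $e$ has such a trap.
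\end{proof}

We now transfer $v_2$ from the parabolic cycle of a node to the cycle that bifurcates from it.

\begin{lem}\label{l:transfer}
Let $e$ be a $(p,q)$-node, and let $N$ be a neighborhood of $e$ in $\Ec$. Then $N$ contains a $(pq,q')$-node for every sufficiently large $q'$.
\end{lem}

\begin{proof}
For $f\in\Ec$ near $e$, let $\alpha(f)$ be the fixed point of $f^p$ that continues the point $v_2$ of $e$, and let $\lambda(f)$ be its multiplier. Since $\lambda^j\ne 1$ for $0<j<q$, there is a local coordinate $\zeta$ centered at $\alpha(f)$, holomorphic in $f$, in which $f^p(\zeta)=\lambda\zeta+O(\zeta^{q+1})$. The coefficient of $\zeta^{q+1}$ in $e^{pq}$ is nonzero because $e$ has only one cycle of petals. After a linear rescaling of $\zeta$, holomorphic in $f$, we get
\begin{equation}\label{e:normal}
f^{pq}(\zeta)=\zeta\,(1+\Psi_f(\zeta)),\qquad \Psi_f(\zeta)=\lambda(f)^q-1-\zeta^q+O(\zeta^{q+1}).
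\end{equation}
By Lemma \ref{l:node}(3), the $e^{pq}$-orbit of $v_1$ converges to $\zeta=0$, necessarily along a direction in which $\zeta^q>0$. Multiplying $\zeta$ by a root of unity of order dividing $q$, we may assume that this direction is the positive real axis.

Let $\zeta_2(f)$ be the coordinate of $v_2$, and set
$$\Phi(f)=\bigl(\zeta_2(f),\,\Psi_f(\zeta_2(f))\bigr)\in\C^2.$$
If $f$ is near $e$ and $\Phi(f)=0$, then $f\in X_p$ and $\rho_p(f)=\rho_p(e)$. By Lemma \ref{l:basic}, the point $e$ is an isolated zero of $\Phi$. Hence $\Phi$ maps every neighborhood of $e$ onto a neighborhood of $0$. So, for all small $r>0$, there are polynomials $f_r$ with $\Phi(f_r)=(r,0)$ and $f_r\to e$ as $r\to 0$. \emph{We claim that $f_r$ is $pq$-tied for small $r$.}

The equation $\Psi_{f_r}(r)=0$ says that $v_2$ is fixed by $F=f_r^{pq}$. Together with \eqref{e:normal}, it gives
\begin{equation}\label{e:psi}
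\Psi_{f_r}(\zeta)=r^q-\zeta^q+O(r^{q+1}+|\zeta|^{q+1}),\qquad F'(r)=1-qr^q+O(r^{q+1}).
\end{equation}
Thus $0<|\rho_{pq}(f_r)|<1$. The minimal period of $v_2$ is a multiple of $p$, since $f_r$ is close to $e$. It equals $pq$, since $f_r^{pi}(r)=\lambda^i r+O(r^2)\ne r$ for $0<i<q$.

It remains to follow the orbit of $v_1$. Set $\eta=\pi/(4q)$. For small $\delta>0$ and $r<\delta/4$, consider the domain
$$V=\{\zeta\mid r/2<|\zeta|<\delta,\ |\arg\zeta|<\eta\}.$$
By \eqref{e:psi}, on $V$ we have
$$\Delta(\zeta):=\log\frac{F(\zeta)}{\zeta}=r^q-\zeta^q+O(\delta|\zeta|^q),$$
with a constant independent of $r$ and $\delta$. Fix $\delta$ so small that the following holds on $V$:
\begin{itemize}
\item $|\Delta|<\min\{\eta/2,\log(4/3)\}$;
\item $\operatorname{Im}\Delta$ and $\arg\zeta$ have opposite signs if $|\arg\zeta|\ge\eta/2$;
\item $\operatorname{Re}\Delta>0$ if $|\zeta|\le 2r/3$, and $\operatorname{Re}\Delta<0$ if $|\zeta|\ge 2r$.
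\end{itemize}
Then $F(V)\subset V$. As $V$ is connected and contains the attracting fixed point $r$, all $F$-orbits in $V$ converge to $r$. By our choice of $\zeta$, some point $e^{pqj}(v_1)$ has coordinate $\zeta$ with $0<|\zeta|<\delta$ and $|\arg\zeta|<\eta$. For this $j$ and all small $r$, we have $F^j(v_1)\in V$. This proves the claim.

Some branch of $X_{pq}$ at $e$ contains polynomials $f_r$ with arbitrarily small $r$. On this branch, $\rho_{pq}$ is nonconstant and equals $1$ at $e$. Hence we can parameterize a neighborhood of $e$ in the branch, contained in $N$, by a disk $|\tau|<\varepsilon$ so that $\rho_{pq}=\exp(-\tau^m)$ for some $m\ge 1$. The part of this disk where $|\rho_{pq}|<1$ consists of $m$ open circular sectors. One of them contains a $pq$-tied polynomial, so, by Lemma \ref{l:spread}, it consists of $pq$-tied polynomials. For every large $q'$, its boundary contains a point with $\tau^m=-2\pi i/q'$. This point is a $(pq,q')$-node.
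\end{proof}

The cycle that $v_2$ has left produces a narrow trap.

\begin{lem}\label{l:trap}
Let $e$ be a $(p,q)$-node, and let $O(f)$ be the continuation of its parabolic cycle to $f$ near $e$. If $e'$ is a $(pq,q')$-node close enough to $e$, then $O(e')$ is repelling, at least $q$ rays land at each of its points, and $e'$ has a trap of width at most $1/q$. How close $e'$ has to be does not depend on $q'$.
\end{lem}

\begin{proof}
The cycle $O(e')$ has period $p$, while the parabolic cycle of $e'$ has period $pq$. By Lemma \ref{l:basic}, the cycle $O(e')$ is repelling and contains no critical values.

There are finitely many angles of period less than $pq$. By Lemma \ref{l:node}(1), the corresponding rays of $e$ land at stable points, hence off $O(e)$. By Lemma \ref{l:stable}, the corresponding rays of any $f$ near $e$ land off $O(f)$. Thus the rays landing on $O(e')$ have period at least $pq$, and at least $q$ of them land at each point.

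The narrowest sector at the points of $O(e')$ therefore has width at most $1/q$. It contains one critical value by Lemma \ref{l:narrow}, hence both by Lemma \ref{l:node}(2).
\end{proof}

\section{The construction}

The Main Theorem will follow from Theorem \ref{t:tower}.

\begin{thm}\label{t:tower}
Let $J\subset\R/\Z$ be an open arc, and let $m(n,p)$, for $n,p\ge 1$, be arbitrary positive integers. Then there are an angle $\theta\in J$, a repelling polynomial $f\in\Ec\cap I(\K_\theta)$ with $v_1\ne v_2$, and integers $p_n$, $q_n$ such that the following holds for all $n\ge 1$:
\begin{enumerate}
\item $q_n\ge m(n,p_n)$;
\item $f^{p_n}$ has a fixed point at which at least $q_n$ rays land, and whose multiplier has a logarithm of modulus at most $7/q_n$.
\end{enumerate}
\end{thm}

\begin{proof}
We construct $(p_n,q_n)$-nodes $e_n$ with traps $S_n$, and nested closed balls $B_n\subset\Ec$ centered at $e_n$ of radii at most $2^{-n}$. Let $e_0$ and $S_0$ be given by Lemma \ref{l:start}.

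Suppose that $e_n$ and $S_n$ have been chosen. Let $U_n$ be an open neighborhood of $e_n$ in $\Pc_d$ in which the trap $S_n$ persists. Choose $B_n$, inside the interior of $B_{n-1}$ if $n\ge 1$, so small that all $g\in B_n$ satisfy the following conditions:
\begin{enumerate}
\item[(a)] $g\in U_n$, and $v_1\ne v_2$;
\item[(b)] all cycles of $g$ of period less than $p_n$ are repelling;
\item[(c)] the parabolic cycle of $e_n$ continues to a cycle $O_n(g)$, whose multiplier has a logarithm of modulus at most $7/q_n$;
\item[(d)] if $n\ge 1$, then at least $q_{n-1}$ rays land at each point of $O_{n-1}(g)$.
\end{enumerate}
We also take $B_n$ small enough for Lemma \ref{l:trap}, with $e=e_n$, to apply to the nodes in $B_n$. This is possible. Indeed, (a) and (b) are open conditions that hold at $e_n$ by Lemma \ref{l:basic}, and (c) holds near $e_n$ since $2\pi<7$. Condition (d) holds at $e_n$ by the previous step, and it persists by Lemma \ref{l:stable}.

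Set $p_{n+1}=p_nq_n$. By Lemma \ref{l:transfer}, the interior of $B_n$ contains a $(p_{n+1},q_{n+1})$-node $e_{n+1}$ with
$$q_{n+1}\ge\max\{n+2,\ m(n+1,p_{n+1})\}.$$
By Lemma \ref{l:trap}, at least $q_n$ rays of $e_{n+1}$ land at each point of $O_n(e_{n+1})$, and $e_{n+1}$ has a trap $S_{n+1}$ of width at most $1/q_n$. This completes the inductive step.

Let $f=\lim e_n$, so that $f\in B_n$ for all $n$. Since $\M_d$ is closed, $f\in\M_d$. Since $p_n\to\infty$, condition (b) shows that $f$ is repelling. By (a), its critical values are distinct. Claim (1) holds by construction, and (2) follows from (c) and (d).

By Lemma \ref{l:shift}, we have $f\in\ol{\Sc_d}$. By Theorem \ref{t:kiwi}, there are visible polynomials $g_k\to f$. Fix $n$, and let $J_n$ be the arc of $S_n$. For large $k$, we have $g_k\in U_n$, so all critical values of $g_k$ lie in a sector with arc $J_n$. The external radii through the critical values cannot cross the boundary of this sector. Hence all value angles of $g_k$ lie in $J_n$. The lengths of the arcs $J_n$ tend to $0$. It follows that all value angles of $g_k$ converge to one angle $\theta\in\ol{J_0}\subset J$. By Lemma \ref{l:conv}, we have $f\in I(\K_\theta)$.
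\end{proof}

\begin{proof}[Proof of the Main Theorem]
For $p\ge 1$ and $\delta\ge 0$, let $Z(p,\delta)$ be the set of all $c\in\M_d^u$ such that $u_c^p$ has a fixed point whose multiplier is within $\delta$ of $1$. These sets are compact, and they decrease to $Z(p,0)$ as $\delta\to 0$. The set $Z(p,0)$ is algebraic, since a parabolic cycle of $u_c$ forces $c\in\M_d^u$. Being bounded, it is finite. Hence there is $\delta(n,p)>0$ such that all connected subsets of $Z(p,\delta(n,p))$ have diameter less than $1/n$. Choose $m(n,p)$ so large that
\begin{equation}\label{e:m}
|w|\le\frac{7+4p\log d}{m(n,p)}\quad\text{implies}\quad |\exp(w)-1|\le\delta(n,p).
\end{equation}
Let $\theta$, $f$, $p_n$, $q_n$ be given by Theorem \ref{t:tower} for an arc $J$ and these numbers.

The impression $I(\K_\theta)$ contains the repelling polynomial $f$. By Theorem \ref{t:kiwi}, this implies (1). The polynomial $f\in\Ec$ has two distinct critical values, hence two distinct critical points of multiplicities $a$ and $b$. This proves (3).

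To prove (2), take any $c\in I^u(\theta)$. By Lemma \ref{l:conv}, we have $u_c\in I(\K_\theta)$, so $u_c$ is repelling and has the same rational lamination as $f$. Let $x$ be the fixed point of $f^{p_n}$ from Theorem \ref{t:tower}(2), and let $A$ be the set of arguments of all rays landing at $x$. Then $A$ is also the set of arguments of all rays of $u_c$ landing at some fixed point $y$ of $u_c^{p_n}$. Both the number $|A|\ge q_n$ of rays and their rotation number are the same at $x$ and at $y$. Applying Theorem \ref{t:ply} at both points, we see that the multiplier at $y$ has a logarithm of modulus at most $(7+4p_n\log d)/q_n$. By \eqref{e:m}, we obtain $c\in Z(p_n,\delta(n,p_n))$. The prime end impression $I^u(\theta)$ is nonempty and connected, so its diameter is less than $1/n$. As $n$ is arbitrary, it is a point.

Finally, suppose that $\theta_1,\theta_2,\dots$ is a list, possibly with repetitions, of all angles in $J$ with properties (1)--(3). Choose $f_n\in I(\K_{\theta_n})$. Increase $m(n,p)$ so that it exceeds the number of rays landing at any fixed point of $f_n^p$; this preserves \eqref{e:m}. The argument above yields an angle $\theta\in J$ with properties (1)--(3) and a polynomial $f\in I(\K_\theta)$. By Theorem \ref{t:tower}(2), the rational lamination of $f$ differs from that of $f_n$ for every $n$. Hence $\theta$ is not on the list, a contradiction.
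\end{proof}

The trap $S_0$ was used only to place $\theta$ in $J$. The construction can therefore start at any node, and $f$ can be made arbitrarily close to that node. For example, if $a=1$, then a monic centered conjugate of $-z(1-z)^{d-1}$ is a $(1,2)$-node. So the impressions in the Main Theorem can stretch from the unicritical family to an arbitrarily small neighborhood of this polynomial.

\end{document}
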